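\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\frE}{\mathfrak E}
\newcommand{\Ten}{\mathsf T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title{The Cauchy problem for the energy-critical Maxwell-Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

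\begin{document}

\begin{abstract}
The Maxwell-Schr\"odinger system on $\R^3$ with a defocusing non-linearity $|u|^{\gamma-1}u$ models a charged quantum fluid with pressure. Its energy is sub-critical for $\gamma<5$ and critical for $\gamma=5$. Global well-posedness was known only for $\gamma\le3$, and only for wave functions in $H^2$, by work of Antonelli-Marcati-Scandone \cite{AMS}.

We prove global well-posedness for arbitrary data in the energy space and all $1<\gamma\le5$, including the critical power. The main step is a Strichartz estimate $H^1\to L^4_tL^\infty_x$, with no loss of derivatives, for the Schr\"odinger flow in a large finite-energy Maxwell field. We obtain it from a geometric Littlewood-Paley theory built on the covariant heat equation, an idea taken from Zhao's work \cite{Zhao} on Manton's Chern-Simons-Schr\"odinger equation, together with a parametrix for the evolution of the heat kernel.
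\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The non-linear Maxwell-Schr\"odinger system describes a quantum plasma moving in its own electromagnetic field \cite{ADM,AMS}. The unknowns are a wave function $u:\R\times\R^3\to\mathbb C$ and a magnetic potential $A:\R\times\R^3\to\R^3$. Write $\D=\nabla-iA$ and $\Box=\partial_t^2-\Delta$. In Coulomb gauge the system reads
\begin{equation}\tag{NMS}\label{NMS}
\begin{split}
i\partial_tu+\D\cdot\D u&=\phi[u]\,u+|u|^{\gamma-1}u,\\
\Box A&=\PP J[u,A],\qquad \dv A=0.
\end{split}
\end{equation}
Here $\phi[u]=(-\Delta)^{-1}|u|^2$ is the electric potential, $J[u,A]=2\Im(\overline u\,\D u)$ is the current, and $\PP$ projects onto divergence-free fields. The power term represents the pressure of the fluid.

The system is invariant under translations and under the time reversal $(u,A)(t)\mapsto(\overline u,-A)(-t)$. It formally conserves the charge $\|u\|_{L^2}^2$ and the energy
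\[
\mathcal E=\int_{\R^3}|\D u|^2+\tfrac12\bigl(|\partial_tA|^2+|\nabla A|^2+|\nabla\phi|^2\bigr)+\tfrac2{\gamma+1}|u|^{\gamma+1}\,dx .
\]
As for the Schr\"odinger equation without a field, the quintic power $\gamma=5$ is energy-critical.

\subsection{The Cauchy problem}

\begin{definition}
The \emph{energy space} $\frE$ consists of the triples $(u_0,A_0,A_1)\in H^1\times H^1\times L^2$ with $\dv A_0=\dv A_1=0$. For a compact interval $I$ we set
\[
\cS(I):=C(I;H^1)\cap L^4(I;L^\infty).
\]
A \emph{finite-energy solution} is a distributional solution of \eqref{NMS} such that $(u,A,\partial_tA)$ is continuous with values in $\frE$, and $u\in\cS(I)$ for each compact interval $I$ in its lifespan.
\end{definition}

\begin{theorem}\label{thm:main}
Let $1<\gamma\le5$. Then \eqref{NMS} is globally well-posed in $\frE$:
\begin{itemize}
\item \textup{(Existence).} Every datum in $\frE$ launches a finite-energy solution on $\R\times\R^3$.
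\item \textup{(Uniqueness).} Two finite-energy solutions with the same datum coincide.
\item \textup{(Continuous dependence).} For every $T>0$, the flow map $\frE\to C([-T,T];\frE)$ is continuous.
\item \textup{(Persistence of regularity).} If the datum lies in $H^2\times H^2\times H^1$, then the solution is continuous in that space for all time.
\item \textup{(Conservation laws).} The charge and the energy are constant in time.
\end{itemize}
\end{theorem}

\begin{remark}
No smallness or symmetry is assumed. To our knowledge, well-posedness in $\frE$ was not known for any $\gamma>1$, and global regularity for large data was not known for any $\gamma>3$. Uniqueness is asserted in the class $u\in L^4_tL^\infty_x$; we do not prove it without this condition.
\end{remark}

\begin{remark}
It is asked in \cite[Section 1]{AMS} whether the Lorentz force $|u|^2E+J\times B$ makes sense at finite energy. For the solutions above it does. Indeed $|u|^2,E,B\in L^\infty_tL^2_x$ and $J\in L^4_tL^2_x$ locally in time, so the force lies in $L^4_tL^1_x$.
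\end{remark}

The obstacle to Theorem \ref{thm:main} is linear. The potential is large, depends on time, and has only one derivative in $L^2$. The available Strichartz estimate in $L^2_tL^6_x$ for such potentials loses half a derivative \cite{BT}, and this loss is what confines earlier results to $\gamma\le3$. A critical problem tolerates no loss at all.

\begin{definition}
For $M\ge1$, let $\cA(M)$ be the class of real divergence-free fields $A\in C(\R;H^1)\cap C^1(\R;L^2)$ with
\[
\|A(0)\|_{H^1}+\|\partial_tA(0)\|_{L^2}+\|\Box A\|_{L^1(\R;L^2)}\le M.
\]
\end{definition}

\begin{theorem}[Strichartz estimate without loss]\label{thm:lin}
Let $A\in\cA(M)$, $t_0\in[-1,1]$ and $u_0\in H^1$. The solution of $i\partial_tu+\D\cdot\D u=0$ with $u(t_0)=u_0$ lies in $\cS([-1,1])$, and
\[
\|u\|_{L^\infty_tH^1_x}+\|u\|_{L^4_tL^\infty_x}\le C(M)\|u_0\|_{H^1}.
\]
\end{theorem}

The Sobolev index is the one dictated by scaling, so it cannot be lowered even when $A=0$.

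\subsection{Background and comparison to earlier work}

\subsubsection*{The Maxwell-Schr\"odinger system}
Without the power term, Guo-Nakamitsu-Strauss \cite{GNS} constructed global weak solutions, and Nakamura-Wada \cite{NW} proved global well-posedness above the energy regularity. Bejenaru-Tataru \cite{BT} reached the energy space. Their dispersive estimates lose $\varepsilon$ derivatives on unit cubes, and half a derivative in $L^2_tL^6_x$ on the whole space. Estimates on unit cubes suffice for terms containing a factor of $A$, because the Maxwell field travels at finite speed. They do not control $|u|^{\gamma-1}u$. We take their estimates on unit cubes as our starting point.

\subsubsection*{The system with a power non-linearity}
Local well-posedness of \eqref{NMS} at high regularity is due to Antonelli-D'Amico-Marcati \cite{ADM} and Colin-Watanabe \cite{CW}. The first of these papers also constructs global weak solutions, without uniqueness. The closest result to ours is that of Antonelli-Marcati-Scandone \cite{AMS}. Using a modified energy, they prove global well-posedness in $H^2\times H^\sigma\times H^{\sigma-1}$ for $\frac43\le\sigma<3$ and $1<\gamma\le3$. They identify the absence of magnetic Strichartz estimates as the obstruction at low regularity.

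\subsubsection*{Magnetic Strichartz estimates}
For time-independent potentials with sufficient decay and regularity, estimates without loss are known, see e.g.\ \cite{EGS}. For rough time-dependent potentials, the results of Stefanov \cite{Stefanov} and Georgiev-Stefanov-Tarulli \cite{GST} require smallness in scale-invariant norms, and do not cover $\cA(M)$.

\subsubsection*{The quintic Schr\"odinger equation}
The equation without a field was solved by Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}, and we use their theorem. We transfer it by a profile decomposition in the manner of Bahouri-G\'erard \cite{BG} and Keraani \cite{Keraani}, as Ionescu-Pausader \cite{IP} did on the torus.

\subsection{Overview of the argument}

\subsubsection*{Geometric Littlewood-Paley theory}
Let $H=-\D\cdot\D$. The commutator of $H$ with a Fourier projection is of size $\nabla A$, which is too rough to be treated as an error. Zhao \cite{Zhao} instead localises frequencies by the covariant heat equation. The smoothed field then solves the Schr\"odinger equation up to a \emph{tension field}, which is estimated from its own heat equation, and this propagates a frequency envelope. The method has its roots in \cite{KR,Tao}.

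We follow this scheme with one change. In \cite{Zhao} the connection also flows in the heat-time $s$, whereas we hold it fixed. Our tension field then contains only the electric field, and it is a full derivative smaller than the Fourier commutator. This reduces Theorem \ref{thm:lin} to the bound
\begin{equation}\label{eq:goal}
\|e^{-H/\lambda^2}v\|_{L^p_tL^\infty_x}\lesssim\lambda^{\frac32-\frac2p}\|v(0)\|_{L^2}
\end{equation}
for $L^2$-solutions $v$ and a single exponent $p<4$.

\subsubsection*{Small and large values}
We prove \eqref{eq:goal} by splitting according to the size of $\lambda^{-3/2}\|e^{-H/\lambda^2}v(t)\|_{L^\infty}$, as in Bourgain's level set argument \cite{Bourgain}.

For small values, we use a Strichartz estimate that loses $\theta$ derivatives. A momentum identity whose weight is built from $A$, in the spirit of the bilinear virial identities of Planchon-Vega \cite{PV}, lowers the loss from $\frac12$ to any $\theta>\frac5{16}$.

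A large value means that $v$ correlates with a heat kernel. The free evolution of a heat kernel is radial, so the drift $A\cdot\nabla$ annihilates it in the radial gauge $(x-y)\cdot A=0$. Phases given by line integrals of $A$ are classical, see e.g.\ \cite{Arians}. We truncate ours jointly in space and frequency, and obtain a parametrix on unit time intervals with error $\lambda^{-\delta}$ for any $\delta<\frac13$.

The two bounds give \eqref{eq:goal} when $(p-2)\delta\ge2\theta$. Since $\frac5{16}<\frac13$, some $p<4$ is allowed. Throughout the article we fix
\begin{equation}\label{eq:exps}
\theta=0.32,\qquad\delta=0.33,\qquad p=3.95 .
\end{equation}

\subsection{Outline of the article}
Section \ref{sec:prelim} collects notation and known estimates. The linear theory occupies the next three sections:
\begin{itemize}
\item Section \ref{sec:loss} proves the Strichartz estimate with loss $\frac5{16}$.
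\item Section \ref{sec:param} constructs the parametrix.
\item Section \ref{sec:LP} develops the geometric Littlewood-Paley theory and proves Theorem \ref{thm:lin}.
\end{itemize}
The remaining sections treat the non-linear problem:
\begin{itemize}
\item Section \ref{sec:nls} solves the Schr\"odinger equation in a given field, on a time interval depending only on the size of the data.
\item Section \ref{sec:diff} proves difference estimates and uniqueness.
\item Section \ref{sec:flow} completes the proof of Theorem \ref{thm:main}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The letters $\lambda,\mu,\nu,N$ denote dyadic numbers $1,2,4,\dots$. Fix a smooth radial function $\chi$ equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $S_{\le\lambda}$ be the Fourier multiplier with symbol $\chi(\xi/\lambda)$. We set $S_{>\lambda}=1-S_{\le\lambda}$, $S_1=S_{\le1}$, and $S_\lambda=S_{\le\lambda}-S_{\le\lambda/2}$ for $\lambda\ge2$.

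In Sections \ref{sec:prelim}--\ref{sec:LP} we fix $A\in\cA(M)$ and write $\dot A=\partial_tA$. Implicit constants may depend on $M$ and $\gamma$. The notation $X\lesssim\lambda^{a+}$ means that $X\lesssim_\varepsilon\lambda^{a+\varepsilon}$ for every $\varepsilon>0$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. Space-time norms are taken over $[-1,1]$ unless another interval is specified.

Let $Q$ run over a tiling of $\R^3$ by unit cubes, and define
\[
\|F\|_{\ell^aL^bL^q}:=\Bigl\|\,\|F\|_{L^b_tL^q_x(Q)}\Bigr\|_{\ell^a_Q}.
\]
H\"older's inequality applies in each exponent. Bernstein's inequalities hold in these norms, since the kernels involved decay rapidly at distances larger than one.

Finite speed of propagation gives, on any bounded time interval containing $0$,
\begin{equation}\label{eq:wave}
\|(a,\nabla_{t,x}a)\|_{\ell^2L^\infty L^2}\lesssim\|a(0)\|_{H^1}+\|\partial_ta(0)\|_2+\|\Box a\|_{\ell^2L^1L^2}.
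\end{equation}
Since $L^1L^2\subseteq\ell^2L^1L^2$, the Sobolev and Bernstein inequalities yield
\begin{equation}\label{eq:A}
\|A\|_{\ell^2L^\infty L^6}\lesssim1,\qquad\|S_\mu A\|_{\ell^2L^\infty L^q}\lesssim\mu^{\frac12-\frac3q}\quad(2\le q\le\infty).
\end{equation}

\subsection{The covariant heat flow}
The magnetic Laplacian is
\[
H=H(t)=-\Delta+2iA\cdot\nabla+|A|^2 .
\]
We have $\|(H+\Delta)v\|_2\lesssim\|\nabla v\|_3+\|v\|_6$. Hence $H$ is self-adjoint and non-negative with domain $H^2$, and
\[
\|v\|_{H^1}\sim\|v\|_2+\|\D v\|_2,\qquad\|\D v\|_6\lesssim\|v\|_{H^2}\sim\|v\|_2+\|Hv\|_2 .
\]
The diamagnetic inequality \cite{Simon} and the spectral theorem give
\begin{equation}\label{eq:heat}
|e^{-sH}v|\le e^{s\Delta}|v|,\qquad\|\D e^{-sH}\|_{L^2\to L^2}\le s^{-1/2}.
\end{equation}

We define the \emph{covariant projections}, which depend on $t$, by
\[
P_{\le\lambda}:=e^{-H/\lambda^2},\qquad P_1:=P_{\le1},\qquad P_\lambda:=P_{\le\lambda}-P_{\le\lambda/2}=P_{\le\lambda}\bigl(1-e^{-3H/\lambda^2}\bigr)\quad(\lambda\ge2).
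\]
By \eqref{eq:heat} and the spectral theorem,
\begin{equation}\label{eq:covB}
\|v\|_{H^1}^2\sim\sum_\lambda\lambda^2\|P_\lambda v\|_2^2,\qquad
\|P_\lambda v\|_\infty\lesssim\min\bigl\{\|v\|_\infty,\ \lambda^{\frac32}\|v\|_2,\ \lambda^{-\frac12}\|v\|_{H^2}\bigr\}.
\end{equation}

\subsection{Known dispersive estimates}

\begin{theorem}[Bejenaru-Tataru]\label{thm:BT}
The equation $i\partial_tv=Hv$ is well-posed in $L^2$, with a unitary propagator $U(t,t')$. Its solutions satisfy
\[
\nu^{\frac12}\|S_\nu v\|_{\ell^\infty L^2L^2}+\|S_\nu v\|_{\ell^\infty L^2L^6}\lesssim\nu^{0+}\|v(0)\|_2 .
\]
\end{theorem}

This is \cite[Theorem 9(ii),(iii)]{BT}, in the numbering of the arXiv version, after reversing time. It is stated there for divergence-free $A$ in the space $U^2_WH^1$, with constants depending on that norm. On bounded time intervals that norm is $O(M)$, by Duhamel's formula. Interpolation gives
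\begin{equation}\label{eq:ls}
\|S_\nu v\|_{\ell^\infty L^2L^q}\lesssim\nu^{\frac14-\frac3{2q}+}\|v(0)\|_2\qquad(2\le q\le6).
\end{equation}
In particular $\|v\|_{\ell^\infty L^2L^q}\lesssim_q\|v(0)\|_2$ for $q<6$.

For functions of the form $v(t)=U(t,t_0)v(t_0)-i\int_{t_0}^tU(t,t')F(t')\,dt'$ we set
\[
\|v\|_{\cU}:=\|v(t_0)\|_2+\|F\|_{L^1L^2}.
\]
Different choices of $t_0$ give equivalent norms. By Minkowski's inequality, space-time bounds for $L^2$-solutions extend to $\cU$. If $v\in L^\infty H^2\cap W^{1,1}L^2$, then pairing with $L^2$-solutions shows that $v$ has this form with $F=(i\partial_t-H)v$.

The next lemma is the familiar splitting of the time interval, see \cite{BGT,KTz}.

\begin{lemma}\label{lem:split}
Let $w=S_\nu v$ for some function $v$ on $I\times\R^3$, with $\nu\ge2$. For every ball $B$ of radius $\rho$,
\[
\|w\|_{L^2(I;L^6)}^2+\frac\nu\rho\|w\|_{L^2(I\times B)}^2\lesssim\|w\|_{L^\infty(I;L^2)}\Bigl(\|w\|_{L^\infty(I;L^2)}+\|(i\partial_t+\Delta)w\|_{L^1(I;L^2)}\Bigr).
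\]
\end{lemma}

\begin{proof}
Normalise $\|w\|_{L^\infty L^2}=1$. Divide $I$ into at most $1+\|(i\partial_t+\Delta)w\|_{L^1L^2}$ intervals on which the forcing has norm at most one. On each of them the left side is $O(1)$, by the endpoint Strichartz estimate \cite{KT} and Kato's local smoothing estimate for $e^{it\Delta}$. Now sum over the intervals.
\end{proof}

\section{A Strichartz estimate with small loss}\label{sec:loss}

\begin{proposition}\label{prop:loss}
Let $i\partial_tv=Hv$ and $\|v(0)\|_2=1$. Then:
\begin{itemize}
\item \textup{(Bound for the magnetic terms).}
\begin{equation}\label{eq:f58}
\|(i\partial_t+\Delta)S_\lambda v\|_{L^2L^2}\lesssim\lambda^{\frac58+}.
\end{equation}
\item \textup{(Strichartz estimate).}
\begin{equation}\label{eq:516}
\|S_\lambda v\|_{L^2L^6}\lesssim\lambda^{\frac5{16}+}.
\end{equation}
\end{itemize}
\end{proposition}

Both bounds are trivial for bounded $\lambda$, and the second follows from the first by Lemma \ref{lem:split}.

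\begin{proof}[Proof of \eqref{eq:f58}]
Let $\lambda$ be large, choose $\mu\sim\lambda^{3/4}$, and write
\[
(i\partial_t+\Delta)v=2iS_{\le\mu}A\cdot\nabla v+2i\dv\bigl((S_{>\mu}A)v\bigr)+|A|^2v .
\]
In the last two terms we place $v$ in $\ell^\infty L^2L^q$ with $q<6$ close to $6$. By \eqref{eq:A} and Bernstein's inequality,
\[
\|S_\lambda\dv((S_{>\mu}A)v)\|_{L^2L^2}\lesssim\lambda^{1+}\mu^{-\frac12}\sim\lambda^{\frac58+},\qquad\|S_\lambda(|A|^2v)\|_{L^2L^2}\lesssim\lambda^{0+}.
\]
In the first term, only the pieces $S_\nu v$ with $\nu\sim\lambda$ contribute. Placing $S_{\le\mu}A$ in $\ell^2L^\infty L^\infty$ bounds it by $\mu^{1/2}\lambda^{1/2+}$. This is not enough, so we first record a better preliminary bound.

For $\mu'\le\mu$, H\"older's inequality with the exponents $(\infty,2)$ or $(3,6)$ gives
\[
\|S_{\mu'}A\cdot\nabla S_\nu v\|_{L^2L^2}\lesssim\lambda^{1+}\min\bigl\{(\mu'/\lambda)^{\frac12},\,(\mu')^{-\frac12}\bigr\}.
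\]
Summing in $\mu'$, we obtain for all $\lambda$
\begin{equation}\label{eq:f34}
\|(i\partial_t+\Delta)S_\lambda v\|_{L^2L^2}\lesssim\lambda^{\frac34+}.
\end{equation}

To improve this to $\lambda^{5/8+}$, it suffices by symmetry to treat $(S_{\le\mu}A^1)\,\partial_1S_\nu v$, where $A^1$ is the first component of $A$. Let $\chi_Q$ be translates of a smooth cut-off with $\chi_Q=1$ on $Q$, and put
\[
Z:=\chi_QS_{\le\mu}A^1,\qquad w:=\chi_QS_\nu v,\qquad F:=(i\partial_t+\Delta)w .
\]
By \eqref{eq:ls} and \eqref{eq:f34}, uniformly in $Q$,
\begin{equation}\label{eq:wb}
\|w\|_{L^2L^2}\lesssim\lambda^{-\frac12+},\quad\|\nabla w\|_{L^2L^2}\lesssim\lambda^{\frac12+},\quad\|F\|_{L^2L^2}\lesssim\lambda^{\frac34+},\quad\sup_t\|w\|_2\|\nabla w\|_2\lesssim\lambda .
\end{equation}
By \eqref{eq:wave}, the numbers
\[
c_Q:=\sup_t\max_{0\le k\le4}\mu^{-k}\bigl(\|Z\|_{H^{k+1}}+\|\partial_tZ\|_{H^k}\bigr)
\]
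satisfy $\sum_Qc_Q^2\lesssim1$.

Fix a small $\varepsilon>0$ and introduce the weight
\[
a(t,x_1):=\int_{-\infty}^{x_1}\|Z(t,y_1,\cdot)\|_{H^{1+\varepsilon}(\R^2)}^2\,dy_1 .
\]
Sobolev embedding on $\R^2$ gives $|Z|^2\lesssim_\varepsilon\partial_1a$. Differentiating under the integral and using Cauchy-Schwarz gives
\[
|\partial_1^ka|\lesssim\mu^{k+2\varepsilon}c_Q^2\quad(0\le k\le3),\qquad|\partial_ta|\lesssim\mu^{1+2\varepsilon}c_Q^2 .
\]
The momentum identity for $w$ is
\[
\frac d{dt}\int a\,\Im(\overline w\partial_1w)\,dx=\int2\partial_1a\,|\partial_1w|^2+\partial_ta\,\Im(\overline w\partial_1w)-\tfrac12\partial_1^3a\,|w|^2+\Re\bigl(\overline F(2a\partial_1w+w\partial_1a)\bigr)\,dx .
\]
We integrate in time and insert \eqref{eq:wb}. Since $\varepsilon$ is arbitrary,
\[
\|Z\partial_1w\|_{L^2L^2}^2\lesssim\lambda^{0+}c_Q^2\Bigl(\lambda+\mu+\mu^3\lambda^{-1}+\lambda^{\frac34}\bigl(\lambda^{\frac12}+\mu\lambda^{-\frac12}\bigr)\Bigr)\lesssim\lambda^{\frac54+}c_Q^2 .
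\]
Summing over $Q$ completes the proof.
\end{proof}

\section{A parametrix in the radial gauge}\label{sec:param}

The $L^2$-normalised heat kernel at scale $\lambda^{-1}$ and centre $y$ is, up to a constant factor,
\[
g_{\lambda,y}(x):=(4\pi)^{-\frac32}\lambda^{\frac32}e^{-\lambda^2|x-y|^2/4},\qquad\text{so that}\quad\langle v,g_{\lambda,y}\rangle=\lambda^{-\frac32}(e^{\Delta/\lambda^2}v)(y).
\]
Its free evolution $G(\tau)=e^{i\tau\Delta}g_{\lambda,y}$ is a Gaussian, radial about $y$. With $r(\tau):=(\lambda^{-2}+\lambda^2\tau^2)^{1/2}$, it satisfies
\begin{equation}\label{eq:G}
|G|+\lambda^{-1}|\nabla G|\lesssim r^{-\frac32}e^{-|x-y|^2/8r^2}\lesssim(r+|x-y|)^{-\frac32}.
\end{equation}

\begin{proposition}\label{prop:param}
Let $\lambda\ge2$, $t_0\in[-1,1]$ and $y\in\R^3$.
\begin{itemize}
\item \textup{(Parametrix).} There is a real function $\Theta(x)$ such that
\begin{equation}\label{eq:param}
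\sup_{|t|\le2}\|U(t,t_0)g_{\lambda,y}-e^{i\Theta}G(t-t_0)\|_2\lesssim\lambda^{-\delta}.
\end{equation}
\item \textup{(Outgoing state).} There is a symbol $b(\xi)$, homogeneous of degree zero, with $|b|=1$ and $\|b\|_{H^1(\mathbb S^2)}\lesssim\lambda^{1/3}$, such that $\Phi_{t_0,y}:=e^{i(2-t_0)\Delta}b(-i\nabla)g_{\lambda,y}$ satisfies
\begin{equation}\label{eq:out}
\|U(2,t_0)g_{\lambda,y}-\Phi_{t_0,y}\|_2\lesssim\lambda^{-\delta}.
\end{equation}
\item \textup{(Almost orthogonality).} For all $t,t'\in[-1,1]$ and $y,y'\in\R^3$,
\begin{equation}\label{eq:gram}
|\langle\Phi_{t,y},\Phi_{t',y'}\rangle|\lesssim(1+\lambda^2|t-t'|)^{-\frac35}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}[Proof of the parametrix bound \eqref{eq:param}]
We may take $y=0$. Let $\mu_0$ be the largest dyadic number not exceeding $\lambda^{2/3}$. For $\mu\le\mu_0$ define
\[
r_\mu:=\lambda^{\frac23}\mu^{-2},\qquad\chi_\mu(x):=\chi(x/r_\mu),\qquad W_\mu:=\chi_\mu S_\mu A(t_0),\qquad\Theta_\mu(x):=\int_0^1x\cdot W_\mu(\sigma x)\,d\sigma .
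\]
Put $W=\sum_\mu W_\mu$ and $\Theta=\sum_\mu\Theta_\mu$. Both sums have $O(\log\lambda)$ smooth terms. We have $x\cdot\nabla\Theta=x\cdot W$, the vector $\nabla G$ is parallel to $x$, and $\dv A=0$. Therefore
\begin{equation}\label{eq:err}
(i\partial_t-H)(e^{i\Theta}G)=e^{i\Theta}\Bigl(-2i(A-W)\cdot\nabla G+i(\Delta\Theta)G-|A-\nabla\Theta|^2G\Bigr).
\end{equation}
We estimate the right side in $L^1([-2,2];L^2)$.

Let $\rho$ range over $\lambda^{-1},2\lambda^{-1},4\lambda^{-1},\dots$. Set $\Omega_\rho=\{\rho/2<|x|\le\rho\}$, except that $\Omega_{1/\lambda}=\{|x|\le\lambda^{-1}\}$. Since $\int_\R(r(\tau)+\rho)^{-3/2}d\tau\lesssim\lambda^{-1}\rho^{-1/2}$, the bound \eqref{eq:G} implies
\begin{equation}\label{eq:br}
\lambda\|VG\|_{L^1L^2}+\|V\nabla G\|_{L^1L^2}\lesssim[V]:=\sum_\rho\rho^{-\frac12}\sup_t\|V(t)\|_{L^2(\Omega_\rho)}.
\end{equation}

\emph{The drift term.} Decompose
\[
A-W=S_{>\mu_0}A+\sum_{\mu\le\mu_0}(1-\chi_\mu)S_\mu A+\sum_{\mu\le\mu_0}\chi_\mu S_\mu\bigl(A(t)-A(t_0)\bigr).
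\]
Using $\|S_{>\mu_0}A\|_6\lesssim1$ and $\|S_\mu A\|_2\lesssim\mu^{-1}$, we find
\[
[S_{>\mu_0}A]\lesssim\sum_\rho\min\{\rho^{\frac12},\rho^{-\frac12}\mu_0^{-1}\}\lesssim\lambda^{-\frac13},\qquad[(1-\chi_\mu)S_\mu A]\lesssim r_\mu^{-\frac12}\mu^{-1}=\lambda^{-\frac13}.
\]
Each term of the last sum has $L^2$-norm $O(|\tau|)$, where $\tau=t-t_0$. It contributes $\int|\tau|\lambda r^{-3/2}d\tau\lesssim\lambda^{-1/2}$. Thus the drift term is $O(\lambda^{-1/3}\log\lambda)$.

\emph{The potential terms.} As $\mu r_\mu\ge1$, we have $\|\nabla W_\mu\|_2\lesssim1$ and $\|\nabla^2W_\mu\|_2\lesssim\mu$. Hardy's inequality gives $\|W_\mu/|x|\|_2\lesssim1$. Let $R>0$, $\omega\in\mathbb S^2$ and $m=\min\{R,2r_\mu\}$. Differentiating the definition of $\Theta_\mu$,
\begin{align*}
|\Theta_\mu(R\omega)|+R|\nabla\Theta_\mu(R\omega)|&\lesssim\int_0^m\bigl(|W_\mu|+\varrho|\nabla W_\mu|\bigr)(\varrho\omega)\,d\varrho,\\
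R^2|\nabla^2\Theta_\mu(R\omega)|&\lesssim\int_0^m\bigl(\varrho|\nabla W_\mu|+\varrho^2|\nabla^2W_\mu|\bigr)(\varrho\omega)\,d\varrho .
\end{align*}
Apply Cauchy-Schwarz in $\varrho$ and integrate in $\omega$. With all norms taken in $\omega\in\mathbb S^2$,
\begin{equation}\label{eq:Th}
\|\Theta_\mu(R\omega)\|_{L^2}+R\|\nabla\Theta_\mu(R\omega)\|_{L^2}\lesssim m^{\frac12},\qquad R^2\|\nabla^2\Theta_\mu(R\omega)\|_{L^2}\lesssim m^{\frac12}+\mu m^{\frac32}.
\end{equation}
The inequality $\|F\|_{L^4}^2\lesssim\|F\|_{L^2}\|F\|_{H^1}$ on $\mathbb S^2$ then gives $R^2\|\nabla\Theta_\mu(R\omega)\|_{L^4}^2\lesssim m+\mu m^2$. In the second bound of \eqref{eq:Th} the term $m^{1/2}$ may be dropped, because Hardy's inequality also gives $\|\nabla W_\mu/|x|\|_2\lesssim\mu$.

Integrating in $R$, and writing now $m=\min\{\rho,2r_\mu\}$, we obtain
\[
\bigl[\,|\nabla^2\Theta_\mu|+|\nabla\Theta_\mu|^2\bigr]\lesssim\sum_\rho\rho^{-1}\bigl(m+\mu m^{\frac32}+\mu m^2\bigr)\lesssim\log\lambda+\mu r_\mu^{\frac12}+\mu r_\mu\lesssim\lambda^{\frac23}.
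\]
Moreover $[\,|A|^2]\lesssim\sum_\rho\min\{1,\rho^{-1/2}\}\lesssim\log\lambda$, since $A$ is bounded in $L^4\cap L^6$. By \eqref{eq:br}, the last two terms of \eqref{eq:err} are $O(\lambda^{-1/3}\log^2\lambda)$.

Finally, \eqref{eq:Th} shows that $\|(e^{i\Theta}-1)g_{\lambda,0}\|_2\lesssim\lambda^{-1/2}\log\lambda$. Duhamel's formula gives \eqref{eq:param}, since $\delta<\frac13$.
\end{proof}

\begin{proof}[Proof of the outgoing state bound \eqref{eq:out}]
For $|x|\ge2\lambda^{2/3}$ the function $e^{i\Theta(x)}$ depends only on $x/|x|$. Let $b$ be its homogeneous extension. By \eqref{eq:Th}, $\|b\|_{H^1(\mathbb S^2)}\lesssim\sum_\mu r_\mu^{1/2}\lesssim\lambda^{1/3}$. Put $\tau=2-t_0\in[1,3]$. Then $r(\tau)\sim\lambda$, and \eqref{eq:G} gives
\[
\|(e^{i\Theta}-b)G(\tau)\|_2\lesssim\lambda^{-\frac12}.
\]

The kernel of the free propagator shows that, with the unitary Fourier transform,
\[
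\bigl\|e^{i\tau\Delta}h-(2i\tau)^{-\frac32}e^{i|x|^2/4\tau}\widehat h(x/2\tau)\bigr\|_2=\|(e^{i|x|^2/4\tau}-1)h\|_2\lesssim\|\nabla\widehat h\|_2 .
\]
Apply this to $h=g_{\lambda,0}$ and to $h=b(-i\nabla)g_{\lambda,0}$. In both cases $\|\nabla\widehat h\|_2\lesssim\lambda^{-1}\|b\|_{H^1(\mathbb S^2)}\lesssim\lambda^{-2/3}$. Since $b(x/2\tau)=b(x)$, we conclude that $\|bG(\tau)-\Phi_{t_0,0}\|_2\lesssim\lambda^{-2/3}$. Together with \eqref{eq:param}, this proves \eqref{eq:out}.
\end{proof}

\begin{proof}[Proof of almost orthogonality \eqref{eq:gram}]
We may assume $L:=\lambda^2(t-t')\ge1$. By unitarity, \eqref{eq:out}, \eqref{eq:param} and \eqref{eq:G},
\[
|\langle\Phi_{t,y},\Phi_{t',y'}\rangle|\lesssim\lambda^{-\delta}+|\langle U(t',t)g_{\lambda,y},g_{\lambda,y'}\rangle|\lesssim\lambda^{-\delta}+L^{-\frac32}.
\]
This suffices if $L\le\lambda^{11/20}$, since $\delta=\frac35\cdot\frac{11}{20}$. Suppose then that $L>\lambda^{11/20}$.

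Let $b,b'$ be the two symbols, $\beta=b\overline{b'}$, and $z=\lambda(y'-y)$. By Plancherel's theorem, the inner product is a constant multiple of
\[
\mathcal I=\int_{\mathbb S^2}\beta(\omega)k_2(z\cdot\omega)\,d\omega,\qquad k_j(\zeta):=\int_0^\infty e^{i(L\varrho^2+\zeta\varrho)}e^{-2\varrho^2}\varrho^j\,d\varrho .
\]
If $|z|\le L^{3/4}$, then $|k_2(z\cdot\omega)|\lesssim L^{-3/4}$. Indeed, the range $\varrho\le L^{-1/4}$ is estimated trivially. On the remaining range the derivative of the phase is monotone and at least $L^{3/4}$.

Now let $|z|>L^{3/4}$. Van der Corput's lemma gives $|k_1|+|k_2|\lesssim L^{-1/2}$, and $k_1'=ik_2$. Take polar coordinates $(\vartheta,\varphi)$ about $z$, and set $B(\vartheta)=\int_0^{2\pi}\beta\,d\varphi$. Then
\[
\mathcal I=\int_0^\pi B(\vartheta)\,k_2(|z|\cos\vartheta)\sin\vartheta\,d\vartheta .
\]
The two polar caps of radius $|z|^{-1}$ contribute $O(L^{-1/2}|z|^{-2})$. On the remaining range, Cauchy-Schwarz gives
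\[
\int|B'|\,d\vartheta\lesssim\|\beta\|_{H^1(\mathbb S^2)}\Bigl(\int\frac{d\vartheta}{\sin\vartheta}\Bigr)^{\frac12}\lesssim\lambda^{\frac13}\log^{\frac12}(2|z|).
\]
One integration by parts in $\vartheta$ therefore yields
\[
|\mathcal I|\lesssim\lambda^{\frac13}L^{-\frac12}|z|^{-1}\log^{\frac12}(2|z|)\lesssim L^{\frac{20}{33}-\frac54+}\lesssim L^{-\frac35}.\qedhere
\]
\end{proof}

\section{Geometric Littlewood-Paley theory}\label{sec:LP}

\subsection{Estimates at a single scale}

\begin{proposition}\label{prop:dyadic}
For $v\in\cU$ the following hold:
\begin{itemize}
\item \textup{(Estimate with loss).}
\begin{equation}\label{eq:d2}
\|P_{\le\lambda}v\|_{L^2L^\infty}\lesssim\lambda^{\frac12+\theta}\|v\|_{\cU}.
\end{equation}
\item \textup{(Scale-invariant estimate).}
\begin{equation}\label{eq:dp}
\|P_{\le\lambda}v\|_{L^pL^\infty}\lesssim\lambda^{\frac32-\frac2p}\|v\|_{\cU}.
\end{equation}
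\end{itemize}
\end{proposition}

It suffices to treat $\lambda\ge2$ and solutions of $i\partial_tv=Hv$ with $\|v(0)\|_2=1$.

\begin{proof}[Proof of \eqref{eq:d2}]
Let $\widetilde S_\nu$ be a slightly wider projection with $\widetilde S_\nu S_\nu=S_\nu$. By \eqref{eq:heat} and duality, the operator $P_{\le\lambda}\widetilde S_\nu$ maps $L^2\to L^\infty$ with norm $\lesssim\lambda^{3/2}\min\{1,\lambda/\nu\}$. It is also bounded on $L^\infty$. Interpolating and using \eqref{eq:516},
\[
\|P_{\le\lambda}v\|_{L^2L^\infty}\lesssim\sum_\nu\lambda^{\frac12}\min\{1,\lambda/\nu\}^{\frac13}\|S_\nu v\|_{L^2L^6}\lesssim\lambda^{\frac12+\theta},
\]
because $\frac5{16}<\theta<\frac13$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:dp}]
We first compare the covariant and flat heat flows. Let $s=\lambda^{-2}$. Duhamel's formula reads
\[
(e^{s\Delta}-e^{-sH})h=\int_0^se^{(s-\sigma)\Delta}\bigl(2i\dv(Ae^{-\sigma H}h)+|A|^2e^{-\sigma H}h\bigr)\,d\sigma .
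\]
Since $\|A\|_6\lesssim1$ and $\|e^{-\sigma H}h\|_\infty\lesssim\sigma^{-3/4}\|h\|_2$, we obtain
\begin{equation}\label{eq:cmp}
\|e^{s\Delta}-e^{-sH}\|_{L^2\to L^\infty}\lesssim\int_0^s(s-\sigma)^{-\frac34}\sigma^{-\frac34}d\sigma\lesssim\lambda .
\end{equation}

Put $m(t)=\lambda^{-3/2}\|P_{\le\lambda}v(t)\|_\infty\lesssim1$, and $\alpha_0=C\lambda^{-\delta}$ with $C$ large. We claim that
\begin{equation}\label{eq:level}
|\{t:m(t)>\alpha\}|\lesssim\lambda^{-2}\alpha^{-\frac{10}3}\qquad\text{for }\alpha\ge\alpha_0 .
\end{equation}
Let $t_1,\dots,t_n$ be a maximal $\lambda^{-2}$-separated subset of this set, whose measure is then at most $2n\lambda^{-2}$. By \eqref{eq:cmp} there are points $y_k$ with $|\langle v(t_k),g_{\lambda,y_k}\rangle|\ge\alpha/2$. By unitarity and \eqref{eq:out}, $|\langle v(2),\Phi_{t_k,y_k}\rangle|\ge\alpha/4$. Schur's test for the Gram matrix and \eqref{eq:gram} give
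\[
n\alpha^2\lesssim\sum_k|\langle v(2),\Phi_{t_k,y_k}\rangle|^2\le\max_k\sum_l|\langle\Phi_{t_k,y_k},\Phi_{t_l,y_l}\rangle|\lesssim n^{\frac25}.
\]
Hence $n\lesssim\alpha^{-10/3}$, which proves \eqref{eq:level}.

Since $p>\frac{10}3$, the set $\{m>\alpha_0\}$ contributes $O(\lambda^{-2})$ to $\int m^p\,dt$. By \eqref{eq:d2} and \eqref{eq:exps}, its complement contributes at most
\[
\alpha_0^{p-2}\int m^2\,dt\lesssim\lambda^{-\delta(p-2)+2\theta-2}\le\lambda^{-2}.\qedhere
\]
\end{proof}

\subsection{The tension field}

Because $\dv\dot A=0$, the time derivative of $H$ can be written in two ways,
\[
\dot Hv=2i\dot A\cdot\D v=2i\D\cdot(\dot Av).
\]
We define the \emph{tension field} of a function $u$, at each fixed time $t$, by
\[
\Ten_s[u]:=-i\int_0^se^{-(s-\sigma)H}\dot He^{-\sigma H}u\,d\sigma .
\]
It solves the covariant heat equation $(\partial_s+H)\Ten_s[u]=2\dot A\cdot\D e^{-sH}u$ with zero data.

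\begin{lemma}\label{lem:tension}
Let $s>0$.
\begin{itemize}
\item \textup{(Fixed-time bounds).}
\begin{align}
\|\Ten_s[u]\|_2&\lesssim\int_0^s(s-\sigma)^{-\frac12}\|e^{-\sigma H}u\|_\infty\,d\sigma\lesssim s^{\frac12}\|u\|_\infty,\label{eq:T1}\\
\|\Ten_s[u]\|_2&\lesssim s^{\frac34}\|u\|_{H^2}.\label{eq:T2}
\end{align}
\item \textup{(Equation of motion).} If $u\in\cU$ and $(i\partial_t-H)u=F$, then $e^{-sH}u\in L^\infty H^2\cap W^{1,1}L^2$ and
\begin{equation}\label{eq:Teq}
(i\partial_t-H)e^{-sH}u=e^{-sH}F+\Ten_s[u].
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For \eqref{eq:T1}, use the second form of $\dot H$, the adjoint of the second bound in \eqref{eq:heat}, and $\|\dot A\|_2\lesssim1$. For \eqref{eq:T2}, use the first form. We have $\|\dot A\cdot\D e^{-\sigma H}u\|_{3/2}\lesssim\|u\|_{H^2}$, and $e^{-(s-\sigma)H}$ maps $L^{3/2}\to L^2$ with norm $\lesssim(s-\sigma)^{-1/4}$.

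To prove \eqref{eq:Teq}, start from
\[
e^{-sH(t')}-e^{-sH(t)}=-\int_0^se^{-(s-\sigma)H(t')}\bigl(H(t')-H(t)\bigr)e^{-\sigma H(t)}\,d\sigma .
\]
Here $\|(H(t')-H(t))h\|_{H^{-1}}\lesssim\|A(t')-A(t)\|_2\|h\|_\infty$. The difference quotients of the integrand are thus dominated in $L^2\to L^2$ by $C_s(s-\sigma)^{-1/2}\sigma^{-3/4}$. It follows that $t\mapsto e^{-sH(t)}$ is Lipschitz in operator norm, with strong derivative $-i\Ten_s$. Since $e^{-sH}$ maps $H^{-2}\to H^2$, the product rule gives \eqref{eq:Teq}.
\end{proof}

\subsection{Frequency envelopes}

\begin{proposition}\label{prop:env}
Let $u_0\in H^1$, $t_0\in[-1,1]$ and $u(t)=U(t,t_0)u_0$. Define
\[
c_\lambda:=\lambda\bigl\|(1-e^{-3H(t_0)/\lambda^2})u_0\bigr\|_2+\lambda^{-\frac1{56}}\|u_0\|_{H^1}.
\]
Then $\sum_\lambda c_\lambda^2\lesssim\|u_0\|_{H^1}^2$, and the following hold:
\begin{itemize}
\item \textup{(High frequencies are approximate solutions).} For every $s>0$,
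\begin{equation}\label{eq:high}
\|(1-e^{-sH})u\|_{\cU}\lesssim s^{\frac12}\|u_0\|_{H^1}.
\end{equation}
\item \textup{(Envelope bound).}
\begin{equation}\label{eq:env}
\lambda\|P_\lambda u\|_{L^\infty L^2}+\lambda^{-\frac12}\|P_\lambda u\|_{L^\infty L^\infty}+\lambda^{\frac2p-\frac12}\|P_\lambda u\|_{L^pL^\infty}\lesssim c_\lambda .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Normalise $\|u_0\|_{H^1}=1$. The bound on $\sum c_\lambda^2$ follows from the spectral theorem. Put $z_1=u$, and $z_\lambda=(1-e^{-3H/\lambda^2})u$ for $\lambda\ge2$, so that $P_\lambda u=P_{\le\lambda}z_\lambda$. By \eqref{eq:Teq},
\begin{equation}\label{eq:z}
\|z_\lambda\|_{\cU}\le\|z_\lambda(t_0)\|_2+\|\Ten_{3/\lambda^2}[u]\|_{L^1L^2}.
\end{equation}

Suppose that, for some $0\le a\le\frac32$ and all $s>0$,
\begin{equation}\label{eq:Ka}
\|e^{-sH}u\|_{L^2L^\infty}\lesssim1+s^{-a/2}.
\end{equation}
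By \eqref{eq:heat}, this is true for $a=\frac32$. From \eqref{eq:T1} and \eqref{eq:z} we get $\|z_\lambda\|_{\cU}\lesssim\lambda^{a-1}$. Since $\frac12-\theta>\frac17$, the estimate \eqref{eq:d2} yields
\begin{equation}\label{eq:it}
\|P_\lambda u\|_{L^2L^\infty}\lesssim\lambda^{a-\frac17}.
\end{equation}
We sum in $\lambda$ and use that $e^{-sH}$ is a contraction on $L^\infty$. This gives \eqref{eq:Ka} with $a$ replaced by $\max\{a-\frac17,0\}$, provided $a\ne\frac17$. Starting from $a=\frac32$, the exceptional value never occurs, and we reach $a=0$ in finitely many steps.

Thus \eqref{eq:it} holds with $a=0$, and $\|u\|_{L^2L^\infty}\lesssim1$. Now \eqref{eq:high} follows from \eqref{eq:T1} and \eqref{eq:Teq}.

To gain summability, split $u=P_{\le\mu}u+(1-P_{\le\mu})u$ with $\mu\sim\lambda^{1/8}$. We have $\|P_{\le\mu}u\|_{H^2}\lesssim\mu^2$. Applying \eqref{eq:T2} to the first part, and \eqref{eq:T1} with \eqref{eq:it} to the second,
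\[
\|\Ten_{3/\lambda^2}[u]\|_{L^1L^2}\lesssim\lambda^{-\frac32}\mu^2+\lambda^{-1}\mu^{-\frac17}\lesssim\lambda^{-1-\frac1{56}}.
\]
Hence $\|z_\lambda\|_{\cU}\lesssim\lambda^{-1}c_\lambda$. The bound \eqref{eq:env} follows from \eqref{eq:heat} and \eqref{eq:dp}.
\end{proof}

We sum the pieces by Hedberg's pointwise argument \cite{Hedberg}. On an interval $I$, define
\[
\|y\|_X^p:=\sum_\lambda\bigl(\lambda^{\frac2p-\frac12}\|P_\lambda y\|_{L^pL^\infty}\bigr)^p .
\]

\begin{lemma}\label{lem:sum}
For every $\Lambda\ge1$,
\[
\Bigl\|\sum_{\lambda\ge\Lambda}P_\lambda y\Bigr\|_{L^4L^\infty}^4\lesssim\beta^{4-p}\|y\|_X^p,\qquad\text{where }\beta:=\sup_{\lambda\ge\Lambda}\lambda^{-\frac12}\|P_\lambda y\|_{L^\infty L^\infty}.
\]
\end{lemma}

\begin{proof}
Let $m(t)=\sup_\lambda\lambda^{2/p-1/2}\|P_\lambda y(t)\|_\infty$, so that $\|m\|_{L^p}\le\|y\|_X$. Since $p<4$,
\[
\sum_{\lambda\ge\Lambda}\|P_\lambda y(t)\|_\infty\le\sum_\lambda\min\bigl\{\lambda^{\frac12}\beta,\ \lambda^{\frac12-\frac2p}m(t)\bigr\}\lesssim\beta^{1-\frac p4}m(t)^{\frac p4}.
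\]
Raise this to the fourth power and integrate in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
By \eqref{eq:env}, both $\|u\|_X$ and $\beta$ are $\lesssim\|u_0\|_{H^1}$. Lemma \ref{lem:sum} gives the $L^4L^\infty$-bound, and \eqref{eq:covB} gives the $L^\infty H^1$-bound. Each $P_{\le\lambda}u$ is continuous in $L^2$ and bounded in $H^2$, hence continuous in $H^1$. By \eqref{eq:env}, these functions converge to $u$ in $L^\infty H^1$.
\end{proof}

Pairing with these $H^1$-solutions shows that every $u\in C_tH^1$ with $(i\partial_t-H)u\in L^1L^2$ is given by Duhamel's formula. In particular, for $0\in I\subseteq[-1,1]$,
\begin{equation}\label{eq:inh}
\|u\|_{\cS(I)}\lesssim\|u(0)\|_{H^1}+\|(i\partial_t-H)u\|_{L^1(I;H^1)}.
\end{equation}

\subsection{Local smoothing and the energy identity}

We collect the Fourier-localised estimates in the norm
\[
\|w\|_{Y_\nu}:=\nu^{\frac12}\|w\|_{\ell^\infty L^2L^2}+\|w\|_{\ell^\infty L^2L^6}+\nu^{-\frac5{16}}\|w\|_{L^2L^6}.
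\]
Theorem \ref{thm:BT} and \eqref{eq:516} say that $\|S_\nu v\|_{Y_\nu}\lesssim\nu^{0+}\|v\|_{\cU}$.

\begin{proposition}\label{prop:H1ls}
Let $u(t)=U(t,t_0)u_0$ with $\|u_0\|_{H^1}=1$. Then:
\begin{itemize}
\item \textup{(Local smoothing).}
\begin{equation}\label{eq:H1ls}
\|S_\nu\nabla u\|_{Y_\nu}\lesssim\nu^{0+},\qquad\|\nabla u\|_{\ell^\infty L^2L^q}\lesssim_q1\quad(q<6).
\end{equation}
\item \textup{(Bound for the magnetic terms).}
\begin{equation}\label{eq:H1f}
\|S_\nu(i\partial_t+\Delta)u\|_{L^2L^2}\lesssim\nu^{-\frac15}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}[Proof of \eqref{eq:H1ls}]
We average the heat flow into the resolvents
\[
R_\lambda:=(1+H/\lambda^2)^{-1}=\int_0^\infty e^{-\sigma}e^{-\sigma H/\lambda^2}\,d\sigma .
\]
By \eqref{eq:high}, $\|(1-R_\lambda)u\|_{\cU}\lesssim\lambda^{-1}$. Write $u=\sum_\lambda u^\lambda$, where $u^1=R_1u$ and $u^\lambda=(R_\lambda-R_{\lambda/2})u$. Since $HR_\lambda=\lambda^2(1-R_\lambda)$,
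\[
\|u^\lambda\|_{\cU}\lesssim\lambda^{-1},\qquad\|Hu^\lambda\|_{\cU}\lesssim\lambda .
\]
In particular $\|u^\lambda\|_{L^\infty H^2}\lesssim\lambda$ and $\|u^\lambda\|_{L^\infty H^1}\lesssim1$.

We have $-\Delta u^\lambda=Hu^\lambda-f^\lambda$, where $f^\lambda=2iA\cdot\nabla u^\lambda+|A|^2u^\lambda$ satisfies $\|f^\lambda\|_{L^\infty L^3}\lesssim\lambda$. Applying \eqref{eq:ls} to $u^\lambda$ for $\nu\le\lambda$, and to $Hu^\lambda$ for $\nu>\lambda$,
\[
\|\nabla u^\lambda\|_{\ell^\infty L^2L^3}\lesssim\sum_{\nu\le\lambda}\nu^{\frac34+}\lambda^{-1}+\sum_{\nu>\lambda}\nu^{-1}\lambda\lesssim1 .
\]
Together with \eqref{eq:A}, this gives $\|f^\lambda\|_{L^2L^2}\lesssim1$. By Bernstein's inequality, $\|S_\nu f^\lambda\|_{Y_\nu}\lesssim\nu$. Therefore
\[
\|S_\nu u\|_{Y_\nu}\lesssim\sum_{\lambda\ge\nu}\nu^{0+}\lambda^{-1}+\sum_{\lambda<\nu}\nu^{-2}\bigl(\nu^{0+}\lambda+\nu\bigr)\lesssim\nu^{-1+}.
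\]
This is the first bound in \eqref{eq:H1ls}. The second follows by interpolation, as in \eqref{eq:ls}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:H1f}]
We may assume $\nu\ge8$. Then
\[
S_\nu(A\cdot\nabla u)=S_\nu\bigl(A\cdot\nabla S_{>\nu/8}u+S_{>\nu/8}A\cdot\nabla S_{\le\nu/8}u\bigr).
\]
By \eqref{eq:A} and \eqref{eq:H1ls}, with the H\"older exponents $(6,3)$ and $(4,4)$ respectively, both terms are $O(\nu^{-1/4+})$ in $L^2L^2$. Next, $\nabla(|A|^2u)$ is bounded in $L^2L^{3/2}$, since $u\in L^2L^\infty$ and $\nabla u\in\ell^\infty L^2L^3$. Hence $\|S_\nu(|A|^2u)\|_{L^2L^2}\lesssim\nu^{-1/2}$.
\end{proof}

\begin{lemma}[Energy identity]\label{lem:energy}
If $u\in\cS([t_0,t_1])$ and $(i\partial_t-H)u=F\in L^1H^1$, then
\[
\|\D u\|_2^2\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}-\langle\dot A,J[u,A]\rangle+2\Re\langle\D u,-i\D F\rangle\,dt .
\]
\end{lemma}

\begin{proof}
For $v=e^{-sH}u$, the equation \eqref{eq:Teq} gives
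\[
\frac d{dt}\|\D v\|_2^2=-\langle\dot A,J[v,A]\rangle+2\Re\langle\D v,-i\D e^{-sH}F\rangle+2\Re\langle Hv,-i\Ten_s[u]\rangle .
\]
By \eqref{eq:T1}, the last term is $\lesssim s^{1/2}\|Hv\|_2\|u\|_\infty$. As $s\to0$, the quantity $s^{1/2}\|Hv\|_2$ stays bounded and tends to zero for each $t$. Also $v\to u$ in $H^1$ and $|v|\le\|u\|_\infty$. The identity follows by dominated convergence.
\end{proof}

\section{The non-linear Schr\"odinger equation in a given field}\label{sec:nls}

Write $\cN(u)=\phi[u]u+|u|^{\gamma-1}u$, and consider
\begin{equation}\label{eq:nls}
(i\partial_t-H)u=\cN(u),\qquad u(0)=u_0 .
\end{equation}

\begin{theorem}\label{thm:nls}
Let $1<\gamma\le5$ and $M,R\ge1$. There exist $T\in(0,1]$ and $C$, depending only on $\gamma,M,R$, with the following property. For every $A\in\cA(M)$ and every $u_0$ with $\|u_0\|_{H^1}\le R$, the problem \eqref{eq:nls} has a solution with $\|u\|_{\cS([0,T])}\le C$.
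\end{theorem}

By Hardy's inequality, the map $u\mapsto\phi[u]u$ is Lipschitz on bounded subsets of $H^1$, for both the $H^1$-norm and the $L^2$-norm. For $u,u'$ in such a set we therefore have
\begin{equation}\label{eq:N}
\|\cN(u)\|_{H^1}\lesssim1+\|u\|_\infty^{\gamma-1},\qquad\|\cN(u)-\cN(u')\|_2\lesssim\bigl(1+\|u\|_\infty+\|u'\|_\infty\bigr)^{\gamma-1}\|u-u'\|_2 .
\end{equation}
If $\gamma<5$, H\"older's inequality in time gains a factor $T^{(5-\gamma)/4}$. Theorem \ref{thm:nls} then follows from \eqref{eq:inh}, by a contraction for the $L^\infty L^2$-metric on a ball of $L^\infty H^1\cap L^4L^\infty$.

For the rest of this section, $\gamma=5$.

\subsection{Stability and the equation without a field}

\begin{lemma}[Stability]\label{lem:stab}
For every $K$ there is $\varepsilon_0=\varepsilon_0(M,K)>0$ with the following property. Let $T\le1$, and suppose that
\[
\|\widetilde u\|_{\cS([0,T])}\le K,\qquad\|(i\partial_t-H)\widetilde u-\cN(\widetilde u)\|_{L^1([0,T];H^1)}\le\varepsilon_0 .
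\]
Then \eqref{eq:nls} with $u_0=\widetilde u(0)$ has a solution with $\|u\|_{\cS([0,T])}\le K+1$.
\end{lemma}

\begin{proof}
If $u,u'$ have norm at most $K+1$ in $\cS(I)$, then
\[
\|\cN(u)-\cN(u')\|_{L^1(I;H^1)}\lesssim_K\bigl(|I|+\|u\|_{L^4(I;L^\infty)}+\|u'\|_{L^4(I;L^\infty)}\bigr)\|u-u'\|_{\cS(I)}.
\]
Divide $[0,T]$ into $O_K(1)$ intervals on which $|I|+\|\widetilde u\|_{L^4(I;L^\infty)}$ is small. On each of them we solve for $u-\widetilde u$ by contraction, using \eqref{eq:inh}. The bound on the difference grows by a fixed factor from one interval to the next, so it stays small if $\varepsilon_0$ is small.
\end{proof}

We use the following form of \cite[Theorem 1.1, Corollary 1.2, Lemmas 3.1 and 3.12]{CKSTT}.

\begin{theorem}[Colliander-Keel-Staffilani-Takaoka-Tao]\label{thm:CKSTT}
Let $\|\psi\|_{\dot H^1}\le R$ and $\tau_0\in[-\infty,\infty)$. There is a global solution of
\[
v(\tau)=e^{i\tau\Delta}\psi-i\int_{\tau_0}^\tau e^{i(\tau-\sigma)\Delta}|v|^4v(\sigma)\,d\sigma
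\]
with $\|v\|_{L^\infty(\R;\dot H^1)}+\|v\|_{L^4(\R;L^\infty)}\le C(R)\|\psi\|_{\dot H^1}$.
\end{theorem}

The free flow maps $\dot H^1$ into the closure of $C_c^\infty(\R^{1+3})$ in $L^4L^\infty$, by the flat Strichartz estimate and density. By Duhamel's formula, $v$ lies in this closure as well.

\subsection{Concentrating linear waves}

Fix a sequence $A_n\in\cA(M)$, with propagators $U_n$. A \emph{frame} is a sequence $\cO=(N_n,t_n,x_n)$ with $N_n\to\infty$ dyadic and $t_n\to0$. We associate with it the rescalings
\[
\cR_nv(t,x):=N_n^{\frac12}v\bigl(N_n^2(t-t_n),N_n(x-x_n)\bigr),\qquad\Gamma_n\psi:=S_{>1}\bigl[N_n^{\frac12}\psi(N_n(\cdot-x_n))\bigr].
\]
The map $\cR_n$ preserves the norms of $L^\infty\dot H^1$ and $L^4L^\infty$. The maps $\Gamma_n:\dot H^1\to H^1$ are uniformly bounded. For fixed $\psi$ we have $\|\Gamma_n\psi\|_2\to0$, and the cut-off $S_{>1}$ changes the rescaled function by $o(1)$ in $\dot H^1$.

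Two frames are \emph{orthogonal} if
\[
|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_n|x_n-x_n'|\to\infty .
\]
A \emph{linear sequence} is a sequence $y_n(t)=U_n(t,0)y_n(0)$ that is bounded in $H^1$. It has \emph{trace} $\psi$ on $\cO$ if $(\cR_n^{-1}y_n)(0)\rightharpoonup\psi$ weakly in $\dot H^1$. A trace always exists after passing to a subsequence.

\begin{lemma}\label{lem:frames}
Let $\cO$ be a frame and $\psi\in\dot H^1$.
\begin{itemize}
\item \textup{(Local compactness).} If a linear sequence $y_n$ has trace $\psi$ on $\cO$, then $\cR_n^{-1}y_n\to e^{i\tau\Delta}\psi$ in distributions, and
\begin{equation}\label{eq:cpt}
\nabla\cR_n^{-1}y_n\to\nabla e^{i\tau\Delta}\psi\qquad\text{in }L^2_{\mathrm{loc}}(\R^{1+3}).
\end{equation}
\item \textup{(No refocusing).}
\begin{equation}\label{eq:bubble}
\|U_n(t,t_n)\Gamma_n\psi-\cR_ne^{i\tau\Delta}\psi\|_{L^4([-1,1];L^\infty)}\to0 .
\end{equation}
\end{itemize}
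\end{lemma}

In both proofs we write $N=N_n$.

\begin{proof}[Proof of local compactness \eqref{eq:cpt}]
Let $\widetilde y_n=\cR_n^{-1}y_n$. The function $(i\partial_t+\Delta)y_n$ is bounded in $L^\infty L^{3/2}$. By scaling, $(i\partial_\tau+\Delta)\widetilde y_n=O(N^{-1/2})$ in the same norm. Testing against free Schwartz solutions shows that $\widetilde y_n(\tau)\rightharpoonup e^{i\tau\Delta}\psi$ in $\dot H^1$ for each $\tau$. Hence, for each dyadic $K$, the functions $\nabla S_{\le K}\widetilde y_n$ converge pointwise and boundedly.

It remains to control the high frequencies on $\{|\tau|,|x|\le\rho\}$. In the original variables, this set is a time interval of length $2\rho N^{-2}$ times a ball of radius $\rho/N$. By \eqref{eq:H1f}, the forcing of $S_\nu\nabla y_n$ on that interval is $O_\rho(N^{-1}\nu^{4/5})$ in $L^1L^2$. Lemma \ref{lem:split} gives
\[
\|\nabla S_{>K}\widetilde y_n\|_{L^2(|\tau|,|x|\le\rho)}\lesssim_\rho N\sum_{\nu>KN}\Bigl(\frac{1+N^{-1}\nu^{4/5}}{N\nu}\Bigr)^{\frac12}\lesssim K^{-\frac12}+N^{-\frac1{10}}.
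\]
Let $n\to\infty$, and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of no refocusing \eqref{eq:bubble}]
By Theorem \ref{thm:lin}, the difference is a uniformly bounded linear function of $\psi\in\dot H^1$. The translates of a Gaussian span a dense subspace of $\dot H^1$. After adjusting $x_n$, it therefore suffices to show that $w:=u-V\to0$ in $L^4L^\infty$, where
\[
u:=N^{-1}U_n(t,t_n)g_{N,x_n},\qquad V:=N^{-1}e^{i(t-t_n)\Delta}g_{N,x_n}.
\]

With $\tau=N^2(t-t_n)$, we have $\|V\|_\infty\lesssim N^{1/2}\langle\tau\rangle^{-3/2}$ and $\|V\|_{H^2}\lesssim N$. By \eqref{eq:covB},
\[
\|P_\lambda V\|_\infty\lesssim N^{\frac12}\langle\tau\rangle^{-\frac34}\min\{1,N/\lambda\}^{\frac14}.
\]
Since $0<\frac2p-\frac12<\frac14$, it follows that $\|V\|_X\lesssim1$. By \eqref{eq:env}, also $\|w\|_X\lesssim1$. In view of Lemma \ref{lem:sum}, we need only show that $\lambda^{-1/2}\|P_\lambda w(t)\|_\infty\to0$ uniformly in $\lambda$ and $t$. Fix a large $K$. There are four cases.
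\begin{itemize}
\item If $\lambda\le N/K$, the quantity is $\lesssim\lambda\|w\|_2\lesssim K^{-1}$.
\item If $\lambda\ge KN$, it is $\lesssim N/\lambda+\lambda^{-1/56}\le K^{-1}+o(1)$, by \eqref{eq:env} and \eqref{eq:covB}.
\item Let $N/K<\lambda<KN$ and $|\tau|\le K^2$. We have $\|(H+\Delta)V\|_2\lesssim N^{1/2}$, so Duhamel's formula gives $\lambda\|w\|_2\lesssim K^3N^{-1/2}$.
\item Let $N/K<\lambda<KN$ and $|\tau|>K^2$. By \eqref{eq:param}, $w=(e^{i\Theta}-1)V$ up to an error $O(N^{-1-\delta})$ in $L^2$. The quantity is therefore $\lesssim\lambda^{-1/2}\|V\|_\infty+\lambda N^{-1-\delta}\lesssim K^{-5/2}+KN^{-\delta}$.
\end{itemize}
Let $n\to\infty$, and then $K\to\infty$.
\end{proof}

The first part of the lemma shows that the trace is determined by the distributional limit of $\cR_n^{-1}y_n$. We draw two consequences.
\begin{enumerate}
\item[(a)] The sequence $U_n(t,t_n)\Gamma_n\psi$ has trace $\psi$ on $\cO$, and trace zero on every orthogonal frame. For the latter, use \eqref{eq:bubble} and approximate $e^{i\tau\Delta}\psi$ in $L^4L^\infty$ by test functions.
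\item[(b)] If a linear sequence has trace zero on $\cO$ and a non-zero trace on $\cO'$, then the two frames are orthogonal. Otherwise their relative parameters converge along a subsequence, and the two distributional limits are rescalings of one another.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:nls} in the critical case}

Suppose that the theorem fails for some $M,R$. Then there are $A_n\in\cA(M)$ and data $u_{0,n}$ with $\|u_{0,n}\|_{H^1}\le R$, such that \eqref{eq:nls} has no solution on $I_n=[0,1/n]$ of norm at most $n$. We construct solutions with bounded norms along a subsequence, which is a contradiction. Constants may now depend on $R$, and space-time norms are taken over $I_n$.

\subsubsection*{Linear profiles}
Let $y_n^0=U_n(t,0)u_{0,n}$. Given the linear sequence $y_n^k$, set
\[
\beta_k:=\limsup_{n\to\infty}\ \sup_{\nu\ge n^{1/4}}\nu^{-\frac12}\|S_{\le\nu}y_n^k\|_{L^\infty L^\infty}.
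\]
If $\beta_k=0$, we stop. Otherwise we choose a frequency, a time in $I_n$ and a point at which the supremum is nearly attained. Along a subsequence, this gives a frame $\cO^{k+1}$ on which $y_n^k$ has a trace $\psi^{k+1}$ with $\|\psi^{k+1}\|_{\dot H^1}\gtrsim\beta_k$. Put
\[
y_n^{k+1}:=y_n^k-U_n(t,t_n^{k+1})\Gamma_n^{k+1}\psi^{k+1}.
\]
By (a), (b) and induction, the frames are pairwise orthogonal, and $y_n^k$ has trace zero on $\cO^1,\dots,\cO^k$. Consequently $y_n^0$ has trace $\psi^j$ on $\cO^j$.

Consider the Hilbert norm $\|h\|_t^2=\|h\|_2^2+\|(\nabla-iA_n(t))h\|_2^2$. By Lemma \ref{lem:energy}, along a linear sequence it varies by $o(1)$ over $I_n$. At the time $t=t_n^{k+1}$, with $\psi=\psi^{k+1}$,
\[
\langle y_n^k(t),\Gamma_n^{k+1}\psi\rangle_t\to\|\psi\|_{\dot H^1}^2,\qquad\|\Gamma_n^{k+1}\psi\|_t^2\to\|\psi\|_{\dot H^1}^2 .
\]
To see that the terms containing $A_n$ vanish, approximate $\psi$ by a test function. Its rescaling tends to zero in $L^3$, and the gradient of its rescaling tends to zero in $L^{3/2}$. We deduce that
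\[
\|y_n^k(0)\|_0^2=\|y_n^{k+1}(0)\|_0^2+\|\psi^{k+1}\|_{\dot H^1}^2+o(1).
\]
After a diagonal argument, we have $\sum_j\|\psi^j\|_{\dot H^1}^2\lesssim1$ and $\limsup_n\|y_n^k(0)\|_{H^1}\lesssim1$ uniformly in $k$. Either the process stops or $\beta_k\to0$.

We claim that
\begin{equation}\label{eq:rem}
\limsup_{n\to\infty}\|y_n^k\|_{L^4L^\infty}\lesssim\beta_k^{c}\qquad\text{for some }c>0 .
\end{equation}
The frequencies $\lambda<n^{1/4}$ contribute $O(n^{-1/4}n^{1/8})$, by \eqref{eq:env}. For $\lambda\ge n^{1/4}$ and dyadic $K$, the bound \eqref{eq:covB} gives
\[
\lambda^{-\frac12}\|P_\lambda y_n^k\|_\infty\lesssim\lambda^{-\frac12}\|S_{\le K\lambda}y_n^k\|_\infty+\lambda\|S_{>K\lambda}y_n^k\|_2\lesssim K^{\frac12}(\beta_k+o(1))+K^{-1}.
\]
Optimising in $K$ and applying Lemma \ref{lem:sum} proves \eqref{eq:rem}.

\subsubsection*{The approximate solution}
We may assume that $\tau_n^j:=-(N_n^j)^2t_n^j$ converges to some $\tau^j\in[-\infty,0]$. Let $v^j$ be the solution given by Theorem \ref{thm:CKSTT} for $(\psi^j,\tau^j)$. Set
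\[
F^j:=|v^j|^4v^j,\qquad F_n^j(t):=(N_n^j)^2\,\Gamma_n^j\bigl[F^j\bigl((N_n^j)^2(t-t_n^j)\bigr)\bigr].
\]
Then $\|F_n^j\|_{L^1H^1}\lesssim\|F^j\|_{L^1\dot H^1}\lesssim\|\psi^j\|_{\dot H^1}^5$. For fixed $k$, define
\[
\widetilde u_n(t):=U_n(t,0)u_{0,n}+\sum_{j\le k}Z_n^j(t),\qquad Z_n^j(t):=-i\int_0^tU_n(t,t')F_n^j(t')\,dt' .
\]
By \eqref{eq:inh}, we have $\|\widetilde u_n\|_{\cS(I_n)}\le K_0$, with $K_0$ independent of $n$ and $k$.

Dropping the index $j$ and writing $\tau=N_n^2(t-t_n)$, a change of variables gives
\[
Z_n(t)=-i\int_{\tau_n}^\tau U_n(t,t_n+\sigma N_n^{-2})\Gamma_nF(\sigma)\,d\sigma .
\]
For each fixed $\sigma$, we apply Lemma \ref{lem:frames} and (a) to the integrand, in the frame translated by $\sigma N_n^{-2}$. Since $F\in L^1\dot H^1$, dominated convergence in $\sigma$ shows two things. First, $Z_n^j-\cR_n^j(v^j-e^{i\tau\Delta}\psi^j)\to0$ in $L^4L^\infty$. Second, the rescaled gradient of this difference tends to zero in $L^2_{\mathrm{loc}}$ in the frame $\cO^j$, and that of $Z_n^j$ tends to zero in the other frames. Adding the linear part, we obtain
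\begin{gather}
\widetilde u_n=\sum_{j\le k}\cR_n^jv^j+y_n^k+o(1)\qquad\text{in }L^4L^\infty,\label{eq:dec}\\
\mathbf 1_{I_n^j}(\tau)\,\nabla\bigl((\cR_n^j)^{-1}\widetilde u_n-v^j\bigr)\to0\qquad\text{in }L^2_{\mathrm{loc}}(\R^{1+3}),\label{eq:grad}
\end{gather}
where $I_n^j=(N_n^j)^2(I_n-t_n^j)$.

\subsubsection*{The error}
The function $\widetilde u_n$ solves \eqref{eq:nls} up to the error $e_n=\sum_{j\le k}F_n^j-\cN(\widetilde u_n)$. The Hartree term is $O(1/n)$ in $L^1H^1$. Next, $\|F_n^j\|_{L^1L^2}\to0$, and
\[
\bigl\||\widetilde u_n|^5\bigr\|_{L^1L^2}\le\|\widetilde u_n\|_{L^\infty L^6}^3\|\widetilde u_n\|_{L^2L^\infty}^2\lesssim n^{-\frac12}.
\]
It remains to estimate the gradient of the quintic terms.

Let $f'(z)$ denote the real derivative of $f(z)=|z|^4z$, and put $V^j=\cR_n^jv^j$. We have $F_n^j-f(V^j)\to0$ in $L^1\dot H^1$, and
\[
\nabla\Bigl(f(\widetilde u_n)-\sum_jf(V^j)\Bigr)=\Bigl(f'(\widetilde u_n)-\sum_jf'(V^j)\Bigr)\nabla\widetilde u_n+\sum_jf'(V^j)\nabla(\widetilde u_n-V^j).
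\]
Each term of the last sum tends to zero in $L^1L^2$. To see this, rescale, approximate $f'(v^j)$ in $L^1L^\infty$ by compactly supported bounded functions, and use \eqref{eq:grad} and the $L^\infty\dot H^1$-bounds.

For the first term, we note that $|V^j|^a|V^l|^{4-a}\to0$ in $L^1L^\infty$ whenever $j\ne l$ and $1\le a\le3$. It suffices to check this when $v^j,v^l$ are test functions. If the two scales are comparable, the supports are eventually disjoint. If $N_n^j/N_n^l\to0$, the norm is $O((N_n^j/N_n^l)^{a/2})$, and the opposite case is symmetric. Hence $f'(\sum_jV^j)-\sum_jf'(V^j)\to0$ in $L^1L^\infty$. With \eqref{eq:dec} and \eqref{eq:rem}, we conclude that
\[
\limsup_{n\to\infty}\|e_n\|_{L^1H^1}\lesssim\limsup_{n\to\infty}\|y_n^k\|_{L^4L^\infty}\lesssim\beta_k^c,
\]
with constants independent of $k$.

Choose $k$ so that this limit is smaller than $\varepsilon_0(M,K_0)$. For large $n$, Lemma \ref{lem:stab} gives a solution on $I_n$ of norm at most $K_0+1$. This is the desired contradiction. \qed

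\section{Difference estimates and uniqueness}\label{sec:diff}

We return to $1<\gamma\le5$, and work on $[0,T]$ with $T\le1$. Differences of potentials are measured in the weak norm
\[
\|a\|_{\mathcal W}:=\|a\|_{\ell^2L^\infty L^q},\qquad q=3.01 .
\]
It controls the norms of $L^\infty L^2$ and $L^\infty L^3$, and it is controlled by the left side of \eqref{eq:wave}. We write $\Box^{-1}$ for the solution operator of the wave equation with zero data.

\begin{proposition}\label{prop:diff}
Let $A,A'\in\cA(M)$. Let $u,u'$ solve \eqref{eq:nls} in the respective fields, with norms at most $K$ in $\cS([0,T])$. Put $w=u-u'$ and $a=A-A'$. Then:
\begin{itemize}
\item \textup{(Wave function difference).} With $\cU$ defined by the field $A$,
\begin{equation}\label{eq:dw}
\|w\|_{\cU}\lesssim_K\|w(0)\|_2+T^{\frac12}\|a\|_{\mathcal W}.
\end{equation}
\item \textup{(Field difference).}
\begin{equation}\label{eq:da}
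\bigl\|\Box^{-1}\PP\bigl(J[u,A]-J[u',A']\bigr)\bigr\|_{\mathcal W}\lesssim_K\|w(0)\|_2+T^{\frac12}\|a\|_{\mathcal W}.
\end{equation}
\end{itemize}
\end{proposition}

By \eqref{eq:N}, both non-linearities are bounded in $L^1H^1$. By Minkowski's inequality, $u$ and $u'$ therefore obey \eqref{eq:H1ls}.

\begin{proof}[Proof of \eqref{eq:dw}]
The difference solves
\[
(i\partial_t-H)w=2ia\cdot\nabla u'+a\cdot(A+A')u'+\cN(u)-\cN(u').
\]
Since $q>3$, the second bound in \eqref{eq:H1ls} gives $\|a\cdot\nabla u'\|_{L^2L^2}\lesssim\|a\|_{\mathcal W}$. The second term obeys the same bound, by H\"older's inequality with exponents $(3,6,\infty)$. The last term is handled by \eqref{eq:N} and Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:da}]
Up to a gradient, which $\PP$ removes, the difference of the currents is
\begin{equation}\label{eq:dJ}
2\Im(\overline w\,\nabla(u+u'))-2A'\Re(\overline w(u+u'))-2a|u|^2 .
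\end{equation}
The last term is $O(T^{1/2}\|a\|_{\mathcal W})$ in $L^1L^2$, so \eqref{eq:wave} applies to it. Let $\mathcal J$ be the sum of the other two terms. By \eqref{eq:dw}, it suffices to bound their contribution by $\|w\|_{\cU}$, which we normalise to one. Since $\|\mathcal J\|_{L^\infty L^1}\lesssim1$, the part $S_1\mathcal J$ is also handled by \eqref{eq:wave}. We will show that
\begin{equation}\label{eq:051}
\|S_\mu\Box^{-1}\PP\mathcal J\|_{\ell^2L^\infty L^2}\lesssim\mu^{-0.51}\qquad(\mu\ge2).
\end{equation}
This is enough by Bernstein's inequality, because $\frac32-\frac3q<0.51$.

For $\mu\ge2$ we have
\begin{equation}\label{eq:wstr}
\|S_\mu\Box^{-1}\PP F\|_{\ell^2L^\infty L^2}\lesssim\min\bigl\{\mu^{\frac12}\|F\|_{\ell^2L^1L^1},\ \mu^{-\frac23}\|F\|_{\ell^2L^{6/5}L^{3/2}}\bigr\}.
\end{equation}
The first bound follows from \eqref{eq:wave} and Bernstein's inequality. For the second, we use the wave Strichartz estimate $\Box^{-1}:L^{6/5}L^{3/2}\to L^\infty\dot H^{2/3}$, see \cite{KT}. We apply it to each $\mathbf 1_QF$, whose solution is supported within distance one of $Q$. The rapid decay of the kernel of $S_\mu\PP$ lets us sum over $Q$.

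The second term of \eqref{eq:dJ} is bounded in $\ell^2L^2L^{3/2}$, by \eqref{eq:A} and the $L^2L^\infty$-bounds for $u,u'$. It therefore satisfies \eqref{eq:051}. We decompose the first term into the products $\Pi_{\nu,\nu'}=\overline{S_\nu w}\,S_{\nu'}\nabla(u+u')$. Set
\[
g_Q(t)=\|S_{\nu'}\nabla(u+u')\|_{L^6(Q)},\qquad h_Q(t)=\|S_\nu w\|_{L^2(Q)}.
\]
Write $(gh)^{6/5}=(g^2)^{3/10}(h^2)^{1/10}(gh^{5/3})^{3/5}$. H\"older's inequality in $t$, and then in $Q$, gives
\[
\|\Pi_{\nu,\nu'}\|_{\ell^2L^{6/5}L^{3/2}}^2\le\sup_Q\|g_Q\|_{L^2_t}\ \sup_Q\|h_Q\|_{L^2_t}^{\frac13}\int_0^T\|g\|_{\ell^6}\|h\|_{\ell^2}^{\frac53}\,dt\lesssim(\nu')^{\frac5{16}+}\nu^{-\frac16+}.
\]
Here we used \eqref{eq:H1ls} for $g$ and Theorem \ref{thm:BT} for $h$. The bound \eqref{eq:H1ls} also gives $\|\Pi_{\nu,\nu'}\|_{\ell^2L^1L^1}\lesssim(\nu')^{-1/2+}$.

We insert these two bounds into \eqref{eq:wstr}. If $\nu'>8\mu$, only $\nu\sim\nu'$ contributes. There are three ranges:
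\begin{itemize}
\item The terms with $\nu'\le8\mu$ sum to $O(\mu^{-\frac23+\frac5{32}+})$.
\item The terms with $8\mu<\nu'\le8\mu^{2.1}$ sum to $O(\mu^{-\frac23+2.1\cdot\frac7{96}+})$.
\item The terms with $\nu'>8\mu^{2.1}$ sum to $O(\mu^{\frac12-1.05+})$, by the first bound in \eqref{eq:wstr}.
\end{itemize}
All three exponents are less than $-0.51$, which proves \eqref{eq:051}.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{thm:main}]
A finite-energy solution has $J\in L^4L^2$ on compact intervals. After extending $A$ as a free wave outside such an interval, we thus have $A\in\cA(M)$ for some $M$. For two solutions with the same datum, \eqref{eq:da} gives $\|a\|_{\mathcal W}\lesssim T^{1/2}\|a\|_{\mathcal W}$. So $a=0$ for small $T$, and then $w=0$ by \eqref{eq:dw}. We conclude by iteration and time reversal.
\end{proof}

\section{Construction and continuity of the flow map}\label{sec:flow}

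\subsection{Existence and conservation laws}
Fix a datum in $\frE$, and let $M=1+\|A_0\|_{H^1}+\|A_1\|_2$. Let $\mathcal K$ be the set of divergence-free fields on $[0,T]$ with data $(A_0,A_1)$ and $\|\Box A\|_{L^2L^2}\le1$. Extended as free waves, these fields lie in $\cA(M)$. By weak compactness of the unit ball of $L^2L^2$, the set $\mathcal K$ is complete for the $\mathcal W$-metric.

For $A\in\mathcal K$, let $u_A$ be the solution given by Theorem \ref{thm:nls}. It is unique by \eqref{eq:dw}. Let $\widetilde A$ solve $\Box\widetilde A=\PP J[u_A,A]$ with data $(A_0,A_1)$. Then
\[
\|\Box\widetilde A\|_{L^2L^2}\lesssim T^{\frac14}\|u_A\|_{\cS}^2 .
\]
By this bound and \eqref{eq:da}, the map $A\mapsto\widetilde A$ is a contraction of $\mathcal K$ for small $T$. Its fixed point gives a finite-energy solution. Both $T$ and the bound on $\|u\|_{\cS}$ depend only on the norm of the datum in $\frE$.

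The charge is conserved, as we see by pairing the equation with $u$. For the energy, let
\[
\mathcal V(u)=\tfrac12\|\nabla\phi[u]\|_2^2+\tfrac2{\gamma+1}\|u\|_{\gamma+1}^{\gamma+1}.
\]
We apply the chain rule to $\mathcal V(S_{\le\lambda}u)$ and let $\lambda\to\infty$. This is justified because $\cN(S_{\le\lambda}u)\to\cN(u)$ in $L^1H^1$ and $\partial_tu\in L^\infty H^{-1}$. Together with the energy identity for the wave equation, we obtain
\[
\frac d{dt}\mathcal V(u)=-2\Re\langle\D u,-i\D\cN(u)\rangle,\qquad\frac d{dt}\tfrac12\|\nabla_{t,x}A\|_2^2=\langle\dot A,J\rangle .
\]
Adding Lemma \ref{lem:energy} shows that $\mathcal E$ is constant.

The two conserved quantities bound $\|u\|_{H^1}$ and $\|\nabla_{t,x}A\|_2$. They also give $\|A(t)\|_2\lesssim1+|t|$. The local construction can therefore be iterated to cover all of $\R$.

\subsection{Continuous dependence}
Let a sequence of data converge in $\frE$. By iteration, it suffices to work on a short interval $[0,T]$ on which the solutions $(u_n,A_n)$ are uniformly bounded. Proposition \ref{prop:diff} and \eqref{eq:wave} show that $(u_n,A_n)\to(u,A)$ in $C([0,T];L^2)$. Also, $\partial_t^2A_n$ is bounded in $L^2H^{-1}$. Hence, whenever $t_n\to t$,
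\[
(u_n,A_n,\partial_tA_n)(t_n)\rightharpoonup(u,A,\partial_tA)(t)\qquad\text{weakly in }\frE .
\]

Every term of $\mathcal E$ is weakly lower semi-continuous, and the total energies converge by conservation. So every term converges separately. It follows that $\nabla_{t,x}A_n(t_n)$ and $(\nabla-iA_n)u_n(t_n)$ converge strongly in $L^2$. Then $A_n(t_n)$ converges in $L^6$ and $u_n(t_n)$ converges in $L^3$, so $u_n(t_n)$ converges in $H^1$. Since the sequence $t_n$ was arbitrary, the convergence is uniform in time.

\subsection{Persistence of regularity}
Let the datum lie in $H^2\times H^2\times H^1$. The local theory of \cite[Section 4]{AMS} holds for every $\gamma>1$. It gives a solution that is continuous in this space on a maximal interval $[0,T^*)$, and whose norm is unbounded if $T^*<\infty$. By uniqueness, this solution agrees with ours. Suppose that $T^*<\infty$, and allow constants to depend on the norms of the finite-energy solution on $[0,T^*]$.

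The equation gives
\begin{equation}\label{eq:H2}
\|u\|_{H^2}\lesssim1+\|\partial_tu\|_2+\|\cN(u)\|_2\lesssim1+\|\partial_tu\|_2+\|u\|_\infty^2 .
\end{equation}
Using $\|\nabla u\|_4^2\lesssim\|u\|_\infty\|u\|_{H^2}$ and \eqref{eq:N}, we also have
\begin{equation}\label{eq:H2b}
\|\nabla J\|_2\lesssim\|u\|_\infty\|u\|_{H^2},\qquad\|\partial_t\cN(u)\|_2\lesssim(1+\|u\|_\infty^4)\|\partial_tu\|_2 .
\end{equation}
For an interval $I=[t_0,t_1]\subset[0,T^*)$ with $|I|\le1$, set
\[
\mathcal Y(I):=\|\partial_tu\|_{L^\infty(I;L^2)}+\|\nabla\nabla_{t,x}A\|_{\ell^2L^\infty(I)L^2}.
\]
This is finite by \eqref{eq:wave}.

Differentiating the Schr\"odinger equation in time gives
\[
(i\partial_t-H)\partial_tu=2i\dot A\cdot\D u+\partial_t\cN(u).
\]
By \eqref{eq:H1ls},
\[
\|\dot A\cdot\D u\|_{L^2(I;L^2)}\le\|\dot A\|_{\ell^2L^\infty L^6}\|\D u\|_{\ell^\infty L^2L^3}\lesssim1+\mathcal Y(I).
\]
We now combine the $L^2$-estimate for $\partial_tu$, justified by difference quotients, with Gronwall's inequality and with \eqref{eq:wave} applied to $\nabla A$. Using \eqref{eq:H2} and \eqref{eq:H2b}, we find
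\[
\mathcal Y(I)\lesssim1+\mathcal Y(\{t_0\})+|I|^{\frac12}\mathcal Y(I).
\]
Iterating over short intervals of a fixed length shows that $\mathcal Y$ remains bounded up to $T^*$. By \eqref{eq:H2b}, $\|\cN(u)\|_2$ remains bounded, and by \eqref{eq:H2} so does $\|u\|_{H^2}$. This contradicts $T^*<\infty$, and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
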